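\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Complete devil's staircases in ergodic optimization]{Complete devil's staircases in ergodic optimization for trigonometric polynomials of arbitrary degree}
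\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that maximizing measures are mode locked along analytic families of expanding circle maps and potentials which satisfy a twist condition: off a closed set of parameters of codimension at least one, a maximizing measure can be chosen locally constant. For $x\mapsto dx \bmod 1$ this applies to the trigonometric polynomials of any fixed degree and to the translates of every real-analytic function. Thus the complete devil's staircase found by Bousch in degree one is present in all degrees. The result also covers the extreme Lyapunov exponents of Blaschke products.
\end{abstract}

\keywords{Ergodic optimization, mode locking, rotation sets, interval exchanges.}
\subjclass{37E10, 37D35, 37E05}
\maketitle

\section{Introduction and statements of main results}

We consider maximizing measures for an \emph{analytic family} $(T_t,f_t)_{t\in U}$. Here $U\subset\R^m$ is open and connected, $T_t$ is a self-map of $\T:=\R/\Z$ of degree $d\ge2$ with $T_t(0)=0$ and $T_t'>1$, $f_t$ is a real function on $\T$, and both $T_t(x)$ and $f_t(x)$ are real-analytic in $(t,x)$. Let $\sigma$ be the shift on $\Sigma:=\{0,\dots,d-1\}^{\Z}$, let $\M(\Sigma)$ be the set of invariant Borel probability measures, and let $\pi_t$ be the coding map of $T_t$ (see Section \ref{sec:families}). Every $T_t$-invariant probability measure is the image of an element of $\M(\Sigma)$, so measures for different parameters can be compared. Put
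\[
\varphi_t(\omega):=f_t(\pi_t(\omega_0\omega_1\dots)),\qquad
\beta(t):=\max_{\mu\in\M(\Sigma)}\int\varphi_t\,d\mu .
\]
A measure attaining the maximum is \emph{maximizing at} $t$. Our subject is the open set of \emph{locked} parameters
\[
\Omega:=\{t\in U:\text{some }\mu\in\M(\Sigma)\text{ is maximizing at all $s$ near $t$}\}.
\]
Its connected components are called \emph{plateaus}. The function $\beta$ is real-analytic on $\Omega$. Hence a measure which is maximizing on a non-empty open part of a plateau is maximizing on all of it.

The first theorem concerns \emph{twisting} families (Def.\ \ref{def:twist}). This condition asks that the derivatives of the Birkhoff sums along two different backward orbits of a point do not agree for all parameters at once. We write $\HD$ for Hausdorff dimension.

\begin{thm}\label{thm:main}
For every twisting analytic family we have
\[
\HD(U\setminus\Omega)\le m-1 .
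\]
More precisely, for all $t$ outside a set of Hausdorff dimension at most $m-1$, every measure $\mu$ which is maximizing at $t$ is maximizing on a neighbourhood of $t$. Moreover, such a $\mu$ is the law of a coding of an interval exchange, and it charges only $O(n)$ words of length $n$.
\end{thm}

\begin{rem*}
If there are at least two plateaus, then $U\setminus\Omega$ disconnects $U$. In that case the bound $m-1$ is attained.
\end{rem*}

For the classical families over linear maps no hypothesis is needed. Let $\chi_k(x):=\exp(2\pi ikx)$. A point of a compact convex set is a \emph{vertex} if its normal cone has non-empty interior.

\begin{thm}\label{thm:linear}
Let $T(x)=dx\bmod1$ with $d\ge2$.
\begin{itemize}
\item[(a)] Let $f:\T\to\R$ be any real-analytic function. There is a closed set of Hausdorff dimension zero in $\R$ such that, on each complementary interval, a single $T$-invariant measure is maximizing for all the translates $f(\cdot-\theta)$.
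\item[(b)] Let $k_1,\dots,k_n$ be any positive integers, and consider the value set
\[
L:=\Big\{\int(\chi_{k_1},\dots,\chi_{k_n})\,d\mu:\ \mu\text{ a $T$-invariant probability}\Big\}\subset\R^{2n}.
\]
The interiors of the normal cones at the vertices of $L$ cover $\R^{2n}$ up to a set of Hausdorff dimension at most $2n-1$. In particular, $L$ is the closed convex hull of its countable set of vertices.
\end{itemize}
\end{thm}

In the third theorem the map varies. For $a\in\mathbb D^{d-1}$, where $\mathbb D$ is the open unit disc, let $T_a$ be the circle map induced by
\[
z\mapsto z\prod_{j=1}^{d-1}\frac{(z-a_j)(1-\bar a_j)}{(1-\bar a_jz)(1-a_j)} .
\]
Up to M\"obius conjugacy, these are all the Blaschke products of degree $d$ with a fixed point in $\mathbb D$.

\begin{thm}\label{thm:blaschke}
The conclusions of Theorem \ref{thm:main} hold for both families $(T_a,\pm\log T_a')$. In particular, the largest and the smallest Lyapunov exponent of $T_a$ are real-analytic in $a$ outside a relatively closed subset of $\mathbb D^{d-1}\subset\R^{2d-2}$ of Hausdorff dimension at most $2d-3$.
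\end{thm}

\begin{example*}
Let $d=2$. For $n=k_1=1$ the set $L$ is the ``fish'' of \cite{Bou}, whose vertices come from the periodic Sturmian measures. For $(k_1,k_2)=(1,3)$ we obtain a four-dimensional analogue. By Theorem \ref{thm:linear}(b), almost every linear functional attains its maximum over this set at a vertex. The functions
\[
\cos2\pi(x-\theta)+\sin6\pi(x-\theta)
\]
trace only a curve of such functionals, which could a priori lie in the exceptional set. Part (a) shows that they have a complete staircase of their own.
\end{example*}

Mode locking was observed numerically by Hunt and Ott \cite{HO}, who conjectured that in typical families the optimum is periodic for almost every parameter. Bousch \cite{Bou} proved both locking and periodicity, off a set of dimension zero, for the doubling map and $\cos2\pi(x-\theta)$. His method identifies the maximizing measures as Sturmian, and it has been carried over to other families with that property (see \cite{FSS,Jen}). For the space of trigonometric polynomials of a given higher degree we know only of numerical results, most recently those of Brown \cite{Bro} in degrees three and five. The shape of value sets is discussed in \cite{Boc}. For merely continuous observables on a full shift, any compact convex set can occur \cite{KW}.

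A second line of work proves that periodic optimization is typical in infinite-dimensional spaces of potentials. We mention Contreras \cite{Con}, Hao, Koval and Li \cite{HKL}, and, closest to our setting, Gao, Shen and Zhang \cite{GSZ}, who treat analytic expanding circle maps and generic families of potentials. These results say nothing about a prescribed family.

The obstacle in a prescribed family is the following. A non-periodic maximizing measure typically forces linear identities on the potential, and in \cite{GSZ} these are broken by a suitable perturbation. A finite-dimensional space need not contain such a perturbation. We show that identities which cannot be broken within the family force locking. To this end we reduce the problem to the maximization of a concave function on a polytope of interval exchanges, and we prove that the gradients of this function form a set of box dimension zero. Our first step, which combines the zero entropy theorem of Gao and Shen \cite{GS} with a transversality count in the manner of Tsujii \cite{Tsu}, follows the strategy of \cite{GSZ}. Twist conditions and the resulting monotonicity were used in ergodic optimization in \cite{LOS}. Interval exchanges appear there through the flowers of Br\'emont \cite{Bre}; see also \cite{HJ,Bro}.

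We stress that our theorems assert locking and not periodicity. In the generality of Theorem \ref{thm:main} nothing more is true, since Remark \ref{rem:aperiodic} exhibits a twisting linear space of trigonometric polynomials with a non-periodic plateau. Whether the particular families of Theorems \ref{thm:linear} and \ref{thm:blaschke} can have such a plateau is not decided here.

\section{Analytic families of expanding circle maps}\label{sec:families}

In this section we fix the coding and collect some preliminary facts. Let $\widetilde T_t$ be the lift of $T_t$ fixing $0$. For $0\le a<d$ put $\tau_{t,a}(x):=\widetilde T_t^{-1}(x+a)$. These maps are increasing contractions of $[0,1]$. We write $\omega\in\Sigma$ as $(p,q)$, with \emph{past} $p=(p_1,p_2,\dots):=(\omega_{-1},\omega_{-2},\dots)$ and \emph{future} $q:=(\omega_0,\omega_1,\dots)$. The coding map
\[
\pi_t(q):=\lim_{n\to\infty}\tau_{t,q_0}\circ\dots\circ\tau_{t,q_n}(0)\in[0,1]
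\]
is non-decreasing for the lexicographic order. It is injective off the set of sequences which are eventually constant without being constant, and that set is null for every invariant measure.

The \emph{slope} of the past $p$ at $x\in[0,1]$ is
\[
S_t(p,x):=\sum_{n\ge1}(f_t\circ\tau_{t,p_n}\circ\dots\circ\tau_{t,p_1})'(x).
\]
It is jointly continuous in $(t,p,x)$. With $\tau:=\tau_{t,p_1}$ it satisfies
\begin{equation}\label{eq:rec}
S_t(p,x)=\tau'(x)\big(f_t'(\tau x)+S_t((p_2,p_3,\dots),\tau x)\big).
\end{equation}
For a subshift $Y\subset\Sigma$ consider the compact set
\[
\Xi(Y):=\{(p,p',q):(p,q),(p',q)\in Y,\ p_1\ne p_1'\}.
\]

\begin{defn}\label{def:twist}
For $\xi=(p,p',q)\in\Xi(\Sigma)$ let $D_\xi(t):=S_t(p,\pi_tq)-S_t(p',\pi_tq)$. The family is \emph{twisting} if no $D_\xi$ vanishes identically on $U$.
\end{defn}

For an open ball $B\subset\R^m$, let $B^{\C}\subset\C^m$ be the concentric ball of twice the radius. Let $\HH=\HH(B)$ be the real Banach algebra of bounded holomorphic functions on $B^\C$ which are real at real points, with the supremum norm.

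\begin{lem}\label{lem:reg}
Every $t_0\in U$ is the centre of a ball $B\subset U$ for which there are $C>0$ and $0<\lambda_0<\lambda<1$ with the following properties.
\begin{itemize}
\item[(a)] $\lambda_0\le\tau_{t,a}'\le\lambda$ on $[0,1]$ for $t\in B$.
\item[(b)] The functions $\varphi(\omega):t\mapsto\varphi_t(\omega)$ lie in $\HH$. If $n\ge0$ and the futures of $\omega,\omega'$ agree in their first $n$ letters, then $\|\varphi(\omega)-\varphi(\omega')\|\le C\lambda^n$.
\item[(c)] The functions $D_\xi$ lie in $\HH$. If $\xi,\xi'$ agree in the first $n$ letters of each of their three entries, then $\|D_\xi-D_{\xi'}\|\le C\lambda^n$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\lambda<1$ larger than all values of the $\tau'_{t_0,a}$, and let $W_\varepsilon$ be the complex $\varepsilon$-neighbourhood of $[0,1]$. Take first $\varepsilon$ and then $B$ small. Then $\tau_{t,a}$ and $f_t$ extend holomorphically to a neighbourhood of the closure of $B^\C\times W_\varepsilon$, with $|\tau'_{t,a}|\le\lambda$ and $\tau_{t,a}(W_\varepsilon)\subset W_{(1+\lambda)\varepsilon/2}$. So the limit defining $\pi_t(q)$ and the series defining $S_t$ converge there at the uniform rate $O(\lambda^n)$. By Cauchy's estimate, $f_t$ and $S_t(p,\cdot)$ are uniformly Lipschitz on $W_{(1+\lambda)\varepsilon/2}$. The assertions follow.
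\end{proof}

Countably many such balls cover $U$. From now on we fix one of them. For $\F\subset\HH$ put
\[
Z(\F):=\{t\in B: h(t)=0\text{ for some }h\in\F\setminus\{0\}\}.
\]

\begin{lem}\label{lem:zeros}
If $\F\subset\HH$ has upper box dimension at most $\eta$, then $\HD(Z(\F))\le m-1+\eta$.
\end{lem}

\begin{proof}
A non-zero $h\in\HH$ vanishes to finite order at each of its zeros. Hence $Z(\F)$ is covered by the countably many sets
\[
Z':=\{t\in B:\ \partial^\alpha h(t)=0\text{ and }|\partial_i\partial^\alpha h(t)|\ge 4c\text{ for some }h\in\F\},
\]
where $\alpha$ is a multi-index, $1\le i\le m$, and $c>0$ is rational. Fix one of them, and fix $\eta'>\eta$. For small $\rho$, cover $\F$ by $O(\rho^{-\eta'})$ balls of radius $\rho$ centred in $\F$. By Cauchy's estimates, for every $t\in Z'$ there is a centre $h_0$ such that $g:=\partial^\alpha h_0$ satisfies
\begin{equation}\label{eq:slab}
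|g(t)|=O(\rho),\qquad|\partial_ig(t)|\ge2c .
\end{equation}
The functions $g$ are uniformly bounded in $C^2$ near $\overline B$. So we can cover $B$ by finitely many cubes, independent of $g$ and $\rho$, on each of which $\partial_ig$ varies by at most $c$. On a cube containing a solution of \eqref{eq:slab} we have $|\partial_ig|\ge c$. Within such a cube, consider a column in the $i$-th direction with base of side $\rho$. The solutions of \eqref{eq:slab} in this column form a set of diameter $O(\rho)$. Therefore $O(\rho^{-(m-1)-\eta'})$ sets of diameter $O(\rho)$ cover $Z'$.
\end{proof}

We shall use two known results. The first is the Main Theorem of \cite{GS}.

\begin{thm}[Gao and Shen]\label{thm:GS}
Let $T$ be a real-analytic expanding circle map and let $f$ be real-analytic. Then either $f=g\circ T-g+c$ with $g$ real-analytic and $c$ constant, or every maximizing measure of $f$ has zero entropy.
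\end{thm}

The second is the Ma\~n\'e--Conze--Guivarc'h lemma (\cite{Sav}; see also \cite[\S6]{Jen}). Let $\psi$ be a H\"older function on an irreducible subshift of finite type, depending only on the future, with maximal average $b$. Then there is a continuous function $u$ of the future such that $\psi+u-u\circ\sigma\le b$. Equality necessarily holds on the support of every maximizing measure.

Let $\omega=(p,q)$ lie in such a support, and let $\omega'=(p,q')$ be admissible. Sum the equality over $\sigma^{-k}\omega$ and the inequality over $\sigma^{-k}\omega'$ for $1\le k\le n$, and let $n\to\infty$. This gives
\begin{equation}\label{eq:sub}
u(q')-u(q)\ge\sum_{k\ge1}\big(\psi(\sigma^{-k}\omega')-\psi(\sigma^{-k}\omega)\big).
\end{equation}
For $\psi=\varphi_t$ the right hand side equals $\int_{\pi_tq}^{\pi_tq'}S_t(p,x)\,dx$.

For $t\in B$ we define the subshift
\[
K_t:=\Big\{\omega\in\Sigma:\ \sum_{j=k}^{l}\big(\varphi_t(\sigma^j\omega)-\beta(t)\big)\ge-\frac{C}{1-\lambda}\ \text{ for all }k\le l\Big\}.
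\]

\begin{lem}\label{lem:K}
An invariant measure is maximizing at $t$ if and only if it is carried by $K_t$. The set $\{(t,\omega):\omega\in K_t\}$ is closed in $B\times\Sigma$.
\end{lem}

\begin{proof}
Let $u$ belong to $\varphi_t$ on $\Sigma$. By \eqref{eq:sub} and Lemma \ref{lem:reg}(b), $u$ varies by at most $C/(1-\lambda)$ on the support of a maximizing measure. There $\varphi_t-\beta(t)=u\circ\sigma-u$, so the support lies in $K_t$. The converse follows by integrating the defining inequality and letting $l-k\to\infty$. Closedness follows from the continuity of $\varphi$ and $\beta$.
\end{proof}

\section{Interval exchanges and constrained optimization}

Let $G$ be a finite directed graph with edge set $E\neq\emptyset$, in which every vertex and every edge lies on a cycle. Write $o(e)$ and $r(e)$ for the initial and the terminal vertex of $e$, and $\Sigma_G$ for the shift of bi-infinite edge paths. A labelling $\ell:E\to\{0,\dots,d-1\}$ induces a map $\ell:\Sigma_G\to\Sigma$.

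\begin{defn}
A labelled graph $G$ is \emph{ordered} if, at each vertex $v$, both the incoming and the outgoing edges are linearly ordered, and $\ell$ is strictly increasing on the forward paths from $v$ with respect to the lexicographic orders.

It is \emph{adapted at} $s\in B$ if moreover the following holds at each vertex $v$. Let $p,p'$ be the labels of two backward paths which enter $v$ by edges $e\prec e'$. Then
\begin{equation}\label{eq:adapted}
S_s(p,x)<S_s(p',x)
\end{equation}
for all $x$ in the convex hull of $\{\pi_sq: q\text{ labels a forward path from }v\}$.
\end{defn}

Up to isomorphism there are only countably many ordered graphs.

\begin{prop}\label{prop:graph}
Let $t\in B$, and let $Y\subset\Sigma$ be a non-empty subshift of finite type with $D_\xi(t)\neq0$ for all $\xi\in\Xi(Y)$. Then there is an ordered graph $G$, adapted at all $s$ near $t$, such that $\M(Y)\subset\ell_*\M(\Sigma_G)$.
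\end{prop}

\begin{proof}
Choose $\delta>0$ with $|D_\xi(t)|\ge2\delta$ on $\Xi(Y)$. Let $G_N$ be the graph whose vertices and edges are the words of $Y$ of lengths $N$ and $N+1$. An edge leads from its prefix to its suffix and is labelled by its first letter. For large $N$, the labels of the bi-infinite paths of $G_N$ are exactly the points of $Y$. For a vertex $w$ put $I_s(w):=\tau_{s,w_0}\circ\dots\circ\tau_{s,w_{N-1}}[0,1]$. This interval has length at most $\lambda^N$.

The slopes belonging to different incoming edges of $G_N$ may interlace, so we are going to split the vertices. For each edge $e$ choose $x_e\in I_t(r(e))$. With $\tau:=\tau_{t,\ell(e)}$, define the affine contraction
\[
A_e(y):=\tau'(x_e)\big(f_t'(\tau x_e)+y\big).
\]
For a backward path $\gamma=\dots e_2e_1$ ending at $w$, with label $p$, put $y(\gamma):=\lim_nA_{e_1}\circ\dots\circ A_{e_n}(0)$. Let $\varepsilon$ be the supremum of $|S_t(p,x)-y(\gamma)|$ over all $w$, all such $\gamma$ and all $x\in I_t(w)$. Since $\tau_{t,\ell(e)}$ maps $I_t(r(e))$ into $I_t(o(e))$, the recursion \eqref{eq:rec} gives $\varepsilon\le\lambda\varepsilon+O(\lambda^N)$, with a constant independent of $N$. We fix $N$ so large that $4\varepsilon<\lambda_0\delta$.

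The compact sets $\Lambda_w:=\{y(\gamma):\gamma\text{ ends at }w\}$ satisfy
\[
\Lambda_w=\bigcup_{r(e)=w}A_e\Lambda_{o(e)} .
\]
Distinct edges into $w$ have distinct labels, and any two backward paths ending at $w$ have a common future in $Y$. Hence the pieces of this union are at mutual distance at least $2\delta-2\varepsilon>\delta$.

Divide $\Lambda_w$ into \emph{blocks}, the classes of the equivalence relation generated by $|y-y'|<\delta$. There are finitely many blocks, and they are compact. Of any two, one lies at least $\delta$ to the left of the other. Each block is contained in a single piece $A_e\Lambda_{o(e)}$, and each $A_e$ maps blocks into blocks.

The vertices of $G$ are the pairs $(w,b)$ with $b$ a block of $\Lambda_w$. For each edge $e$ of $G_N$ and each block $b'$ of $\Lambda_{o(e)}$, we draw an edge $(e,b')$ with label $\ell(e)$ from $(o(e),b')$ to $(r(e),b)$, where $b\supset A_eb'$. The edges leaving $(w,b)$ correspond bijectively to those leaving $w$, and we order them by the last letter of $e$. The edges $(e,b')$ entering $(w,b)$ all have the same $e$, and we order them by the position of $b'$.

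If a backward path of $G$ ends with $(e,b')$, then its projection $\gamma$ to $G_N$ satisfies $y(\gamma)\in A_eb'$. So for $p,p'$ as in \eqref{eq:adapted} and $x\in I_t(w)$ we get
\[
S_t(p',x)-S_t(p,x)\ge\lambda_0\delta-2\varepsilon>\lambda_0\delta/2 .
\]
By uniform continuity, \eqref{eq:adapted} holds on $I_s(w)$ for all $s$ near $t$.

Every point of $Y$ is the label of a path in $G$: at each time, take the block containing the value of $y$ on the past. Hence invariant measures on $Y$ lift to $\Sigma_G$. Finally we discard the edges and vertices that lie on no cycle, which changes no invariant measure.
\end{proof}

For the rest of this section let $G$ be any ordered graph. The edge frequencies of invariant measures on $\Sigma_G$ lie in the polytope
\[
P:=\Big\{z\in[0,1]^E:\ \sum_ez_e=1,\ \ \sum_{o(e)=v}z_e=\sum_{r(e)=v}z_e=:z(v)\text{ for all }v\Big\}.
\]
Let $P_0\subset\R^E$ be the linear space parallel to the affine hull of $P$.

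Given $z\in P$, attach to each vertex $v$ a copy $J_v$ of $[0,z(v))$. Cut it into half-open intervals $J_e^{\rm out}$ of lengths $z_e$, following the order of the outgoing edges. Cut it a second time into intervals $J_e^{\rm in}$, following the order of the incoming edges. The interval exchange $R_z$ of $J:=\bigsqcup_vJ_v$ translates $J_e^{\rm out}$ onto $J_e^{\rm in}$. The \emph{itinerary} of $y\in J$ is the path $\gamma\in\Sigma_G$ with $R_z^ky\in J^{\rm out}_{\gamma_k}$ for all $k$. Its law under Lebesgue measure is an invariant measure $\nu_z$ with $\nu_z[e]=z_e$. We set
\[
\Psi_s(z):=\int\varphi_s\circ\ell\,d\nu_z ,
\]
and we regard $\Psi$ as a map $P\to\HH$. Its gradients with respect to $z$ lie in $\HH\otimes P_0$, that is, they are $P_0$-valued analytic functions of $s$.

Call $z\in P$ \emph{generic} if every integral linear form on $\R^E$ which vanishes at $z$ vanishes on all of $P$. Generic points are dense in $P$ and lie in its relative interior.

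\begin{lem}\label{lem:grad}
The map $\Psi$ is continuous on $P$ and differentiable at every generic point. The closure $\G$ of $\{\nabla\Psi(z):z\text{ generic}\}$ in $\HH\otimes P_0$ is compact and has box dimension zero. Each $\nu_z$ charges at most $n|E|$ paths of length $n$.
\end{lem}

\begin{proof}
The endpoints of the intervals above and the translation lengths of $R_z$ are linear forms in $z$ with coefficients in $\{-1,0,1\}$. Fix a path $e_0\dots e_{n-1}$. The points whose itinerary begins with it form the interval $\bigcap_{k<n}[a_k(z),b_k(z))$, where $[a_k,b_k)$ is $J^{\rm out}_{e_k}$ shifted back by the first $k$ translations. The forms $a_k,b_k$ have integer coefficients of modulus at most $n$, and
\begin{equation}\label{eq:mass}
\nu_z[e_0\dots e_{n-1}]=\big(\min_kb_k(z)-\max_ka_k(z)\big)^+ .
\end{equation}
If this interval is non-empty, then some $R_z^k$ with $k<n$ maps its left endpoint to the left endpoint of some $J_e^{\rm out}$. As $R_z$ is a bijection, at most $n|E|$ of the numbers \eqref{eq:mass} are non-zero.

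Remove from $P$ the zero sets of all those forms with integer coefficients of modulus at most $2n$ which do not vanish on all of $P$. We call the components of the remainder \emph{$n$-cells}. There are at most $(4n+1)^{|E|}$ forms, so the number of $n$-cells is bounded by a polynomial in $n$. On an $n$-cell, each function \eqref{eq:mass} is either zero or a positive linear form with coefficients of modulus at most $2n$.

Let $\varphi^{(n)}(\gamma)\in\HH$ be the value of $\varphi$ at the future $\ell(\gamma_0)\dots\ell(\gamma_{n-1})00\dots$, and put $\Psi^{(n)}(z):=\int\varphi^{(n)}d\nu_z$. By \eqref{eq:mass} and Lemma \ref{lem:reg}(b), $\Psi^{(n)}$ is continuous on $P$ and affine on each $n$-cell, and $\Psi^{(n)}\to\Psi$ uniformly.

On an $n$-cell, $\Psi^{(n)}-\Psi^{(n-1)}$ is a combination of at most $n|E|$ of the forms \eqref{eq:mass}, with coefficients of norm $O(\lambda^n)$. Since $P$ is convex, this difference has Lipschitz constant $O(n^2\lambda^n)$ on $P$. By summation, so does $\Psi-\Psi^{(n)}$. A generic $z$ lies in an $n$-cell for every $n$. Hence $\Psi$ is differentiable at $z$, and
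\[
\|\nabla\Psi(z)-\nabla\Psi^{(n)}(z)\|=O(n^2\lambda^n)
\]
uniformly in $z$. Thus, for each $n$, polynomially many balls of radius $O(n^2\lambda^n)$ cover $\G$.
\end{proof}

\begin{prop}\label{prop:concave}
Let $G$ be adapted at $s$.
\begin{itemize}
\item[(a)] Let $c\in\R^E$, and suppose that $\mu\in\M(\Sigma_G)$ maximizes the integral of $\psi(\gamma):=\varphi_s(\ell\gamma)-c_{\gamma_0}$. Then $\mu=\nu_z$, where $z_e:=\mu[e]$.
\item[(b)] The function $\Psi_s$ is concave on $P$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Put $X(\gamma):=\pi_s(\ell(\gamma_0)\ell(\gamma_1)\dots)$. Let $\gamma,\gamma'$ lie in the support of $\mu$, with $o(\gamma_0)=o(\gamma_0')$ and $\gamma_{-1}\prec\gamma'_{-1}$. Let $p,p'$ be the labels of their pasts. Both paths lie in the same strongly connected component of $G$, on which the normalized restriction of $\mu$ is maximizing. Exchanging their futures gives admissible paths. We apply \eqref{eq:sub} to both exchanges and add. The terms with $u$ and $c$ cancel, and there remains
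\[
0\ge\int_{X(\gamma)}^{X(\gamma')}\big(S_s(p,x)-S_s(p',x)\big)\,dx .
\]
By \eqref{eq:adapted} this forces $X(\gamma)\le X(\gamma')$.

Let $\mu_v$, $\mu_e^{\rm out}$ and $\mu_e^{\rm in}$ be the images under $X$ of the restrictions of $\mu$ to $\{o(\gamma_0)=v\}$, $\{\gamma_0=e\}$ and $\{\gamma_{-1}=e\}$. Then
\[
\mu_v=\sum_{o(e)=v}\mu_e^{\rm out}=\sum_{r(e)=v}\mu_e^{\rm in},\qquad
\mu_e^{\rm out}=(\tau_{s,\ell(e)})_*\mu_e^{\rm in}.
\]
In both sums the supports of the summands follow one another from left to right, possibly touching. For the first sum this holds because $G$ is ordered. For the second it is what we have just proved.

Define $Q$ on $J_v$ as the quantile function $Q(y):=\inf\{x:\mu_v[0,x]>y\}$. Because the supports are ordered, the restrictions of $Q$ to $J_e^{\rm out}$ and $J_e^{\rm in}$ are, up to translation of the variable, the quantile functions of $\mu_e^{\rm out}$ and $\mu_e^{\rm in}$. Therefore
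\[
Q(y)=\tau_{s,\ell(e)}\big(Q(R_zy)\big)\qquad\text{for }y\in J_e^{\rm out}.
\]
Iterating, we see that $Q(y)$ is the value of $X$ on the itinerary of $y$. So the pair $(o(\gamma_0),X(\gamma))$ has the same law under $\nu_z$ as under $\mu$. Off a set which is null for both measures, this pair determines $\gamma_0\gamma_1\dots$. Hence $\mu=\nu_z$.

(b) The function
\[
\Theta(z):=\max\Big\{\int\varphi_s\circ\ell\,d\mu:\ \mu\in\M(\Sigma_G),\ \mu[e]=z_e\text{ for all }e\Big\}
\]
is finite and concave on $P$. At a point $z$ of the relative interior it has a supergradient $c$. A measure attaining $\Theta(z)$ then satisfies the hypothesis of (a), so it equals $\nu_z$. Thus $\Psi_s=\Theta$ on the relative interior. Concavity extends to $P$ because $\Psi_s$ is continuous.
\end{proof}

For $z\in P$, let $\G(z)\subset\G$ be the set of all limits of $\nabla\Psi(z_j)$ along generic sequences $z_j\to z$. It is non-empty and compact, and it does not depend on the parameter. Let $n_e$ be the orthogonal projection to $P_0$ of the $e$-th unit vector of $\R^E$.

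\begin{lem}\label{lem:crit}
Let $G$ be adapted at $s$. A point $z\in P$ maximizes $\Psi_s$ if and only if
\begin{equation}\label{eq:crit}
0\in\conv\{\Gamma(s):\Gamma\in\G(z)\}+\cone\{n_e:z_e=0\}.
\end{equation}
\end{lem}

\begin{proof}
By concavity and passage to the limit,
\[
\Psi_s(z')\le\Psi_s(z)+\langle\Gamma(s),z'-z\rangle\qquad\text{for }\Gamma\in\G(z),\ z'\in P .
\]
Also $\langle n_e,z'-z\rangle=z'_e\ge0$ if $z_e=0$. Hence \eqref{eq:crit} implies that $z$ is a maximum point.

Suppose that \eqref{eq:crit} fails. The set on its right is closed and convex. By separation there are $v\in P_0$ and $\eta>0$ such that $\langle\Gamma(s),v\rangle\ge2\eta$ for all $\Gamma\in\G(z)$, and $v_e\ge0$ whenever $z_e=0$. In particular $z+hv\in P$ for small $h>0$. By compactness of $\G$, we have $\langle\nabla\Psi_s(z'),v\rangle\ge\eta$ for all generic $z'$ near $z$. Fix a small $h$ and let generic points $z'$ tend to $z+hv$ in the inequality
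\[
\Psi_s(z)\le\Psi_s(z')+\langle\nabla\Psi_s(z'),z-z'\rangle .
\]
We obtain $\Psi_s(z)\le\Psi_s(z+hv)-h\eta$, so $z$ is not a maximum point.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}

It suffices to work in the ball $B$. We define two exceptional sets. The first is
\[
\mathcal E_1:=\{t\in B:\ D_\xi(t)=0\text{ for some }\xi\in\Xi(K_t)\}.
\]
For the second, let $G$ be an ordered graph. Consider the constant vector $w_0:=(0,1)\in P_0\oplus\R$ and the following set of $(P_0\oplus\R)$-valued functions of the parameter:
\[
\mathcal W_G:=\{(\Gamma,1):\Gamma\in\G\}\cup\{(n_e,0):e\in E\}.
\]
Let $\F_G\subset\HH$ consist of all Gram determinants $\det(\langle w_i,w_j\rangle)_{0\le i,j\le k}$ with $w_1,\dots,w_k\in\mathcal W_G$ and $k\le\dim P_0+1$. For complex parameters the scalar product is extended bilinearly. Put
\[
\mathcal E_2:=\bigcup_GZ(\F_G).
\]
Recall that determinants which vanish identically do not contribute to $Z(\F_G)$.

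\subsubsection{Proof of `$\HD(\mathcal E_1)\le m-1$'}

Suppose that $f_t=g\circ T_t-g+c$ with $g$ analytic. Then $S_t(p,x)=g'(x)$ for all $p$, so $D_{\xi_0}(t)=0$ for any fixed $\xi_0\in\Xi(\Sigma)$. The family is twisting and $U$ is connected, so every $D_\xi$ is a non-zero element of $\HH$. By Lemma \ref{lem:zeros}, these parameters form a set of dimension at most $m-1$.

For every other $t$, the subshift $K_t$ has zero topological entropy. This follows from Theorem \ref{thm:GS}, Lemma \ref{lem:K} and the variational principle, because the coding of futures is finite-to-one and so preserves entropy. Let $Y_N(t)\supset K_t$ be the subshift of finite type consisting of all sequences whose words of length $N$ occur in $K_t$. Its entropy tends to $0$ as $N\to\infty$.

Hence, for any $\eta>0$, the remaining part of $\mathcal E_1$ is covered by the countably many sets $Z(\{D_\xi:\xi\in\Xi(Y)\})$, where $Y$ is of finite type and has entropy less than $\eta$. By Lemma \ref{lem:reg}(c), each of these families of functions is covered by $O(\exp(3\eta n))$ sets of diameter at most $C\lambda^n$. Lemma \ref{lem:zeros} now gives
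\[
\HD(\mathcal E_1)\le m-1+3\eta/\log(1/\lambda),
\]
and we let $\eta\to0$.

\subsubsection{Proof of `$\HD(\mathcal E_2)\le m-1$'}

By Lemma \ref{lem:grad}, $\mathcal W_G$ and its finite powers have box dimension zero. A Gram determinant is a polynomial in the coordinates of its arguments, so it is Lipschitz on bounded sets. Thus $\F_G$ has box dimension zero. The claim follows from Lemma \ref{lem:zeros}, since there are only countably many $G$.

\subsubsection{Proof of `$B\setminus(\mathcal E_1\cup\mathcal E_2)\subset\Omega$'}

Let $t\in B\setminus(\mathcal E_1\cup\mathcal E_2)$. The compact sets $\Xi(Y_N(t))$ decrease to $\Xi(K_t)$. Since $t\notin\mathcal E_1$, there is an $N$ such that $D_\xi(t)\ne0$ on $\Xi(Y)$, where $Y:=Y_N(t)$.

We have $K_s\subset Y$ for all $s$ near $t$. Otherwise some word of length $N$ which does not occur in $K_t$ would occur, at position $0$, in points of $K_{s_j}$ with $s_j\to t$. This contradicts the closedness in Lemma \ref{lem:K}.

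Take $G$ from Proposition \ref{prop:graph}. For $s$ near $t$, a measure maximizing at $s$ is carried by $Y$, and so it lifts to $\Sigma_G$. The lift maximizes the integral of $\varphi_s\circ\ell$. By Proposition \ref{prop:concave}(a) it is one of the measures $\nu_z$. Consequently
\begin{equation}\label{eq:beta}
\beta(s)=\max_{z\in P}\Psi_s(z)\qquad\text{for all $s$ near $t$}.
\end{equation}

Now let $\mu=\ell_*\nu_z$ be any measure maximizing at $t$. By Lemma \ref{lem:crit}, $w_0$ is a non-negative combination of vectors $(\Gamma(t),1)$ with $\Gamma\in\G(z)$ and $(n_e,0)$ with $z_e=0$. By Carath\'eodory's theorem for cones, we can select functions $w_1,\dots,w_k\in\mathcal W_G$ of these two kinds such that $w_1(t),\dots,w_k(t)$ are linearly independent and
\[
w_0=\sum_{i=1}^k\alpha_iw_i(t),\qquad\alpha_1,\dots,\alpha_k>0 .
\]
The Gram determinant of $w_0,\dots,w_k$ belongs to $\F_G$ and vanishes at $t$. Since $t\notin\mathcal E_2$, it vanishes identically.

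For $s$ near $t$ the vectors $w_1(s),\dots,w_k(s)$ remain independent, so $w_0$ lies in their span. The coefficients depend continuously on $s$ and therefore remain positive. This says that \eqref{eq:crit} holds at $s$ for the same point $z$. By Lemma \ref{lem:crit} and \eqref{eq:beta}, $\mu$ is maximizing at $s$. Finally, $\mu$ is the law of a coding of $R_z$, and by Lemma \ref{lem:grad} it charges at most $n|E|$ words of length $n$. \qed

\subsection{Proof of Theorem \ref{thm:linear}}

Let $T(x)=dx\bmod1$ and $\xi=(p,p',q)\in\Xi(\Sigma)$. Put $x_0=x_0':=\pi(q)$, $x_n:=(x_{n-1}+p_n)/d$ and $x_n':=(x'_{n-1}+p'_n)/d$. For a $C^1$ function $g$ on $\T$ define
\[
D_\xi[g]:=\sum_{n\ge1}d^{-n}\big(g'(x_n)-g'(x_n')\big).
\]
For any family of potentials over the fixed map $T$ we then have $D_\xi(t)=D_\xi[f_t]$.

\subsubsection{Proof of `$D_\xi[\chi_k]\neq0$ for $k\ne0$'}\label{sub:char}

We have $x_n-x_n'=b_n/d^n$ with integers $b_n\equiv b_1\not\equiv0\bmod d$. Some prime divides $d$ to a higher power than it divides $b_1$, and it divides all the $b_n$ to the same power. Hence $k(x_n-x_n')\notin\Z$ for large $n$.

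Let $j\ge1$ be the least index with $k(x_j-x_j')\notin\Z$. Then $k(x_j-x_j')\in d^{-1}\Z\setminus\Z$. In the series
\[
\frac{D_\xi[\chi_k]}{2\pi ik}=\sum_{n\ge j}d^{-n}\big(\chi_k(x_n)-\chi_k(x_n')\big),
\]
the first term therefore has modulus at least $2d^{-j}\sin(\pi/d)$. The moduli of the other terms add up to at most $2d^{-j}/(d-1)$. For $d\ge3$ we are done, because $\sin(\pi/d)\ge2/d>1/(d-1)$. For $d=2$ the two bounds coincide. But then $k(x_{j+1}-x'_{j+1})\equiv\pm1/4\bmod 1$, so the second bound is strict.

\subsubsection{Proof of parts (a) and (b)}

Part (a) is trivial for constant $f$. Otherwise consider
\[
D_\xi[f(\cdot-\theta)]=\sum_{k\ne0}\widehat f(k)\,D_\xi[\chi_k]\,\chi_{-k}(\theta).
\]
This is an absolutely convergent Fourier series in $\theta$, and by \ref{sub:char} it has a non-zero coefficient. So the translates form a twisting family, and Theorem \ref{thm:main} applies with $m=1$.

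For (b) take $f_t:=\sum_j\operatorname{Re}(\bar t_j\chi_{k_j})$ with $t\in\C^n=\R^{2n}$. This family is twisting by \ref{sub:char}, and $\beta$ is the support function of $L$. A measure is maximizing at $t$ exactly when $t$ lies in the normal cone of $L$ at the corresponding point. Hence $\Omega$ is the union of the interiors of the normal cones at the vertices, and the dimension bound follows from Theorem \ref{thm:main}. These interiors are disjoint, so the vertices are countable. The support function of their closed convex hull agrees with $\beta$ on the dense set $\Omega$, so this hull is $L$. \qed

\begin{rem}\label{rem:aperiodic}
A twisting family can have a plateau with no periodic maximizing measure. We show this by flattening potentials on a semicircle, as in \cite{Bou,HJ}.

Let $d=2$. By \cite{BS} there is a semicircle $H=[c,c+\frac12]$, with $2c$ not periodic, which carries exactly one invariant probability measure $\mu$, and this measure is not periodic. Let $\tau:\T\to[c,c+\frac12)$ be the inverse branch of $T$. For real $g\in C^1(\T)$ put $s_g:=\sum_{n\ge1}2^{-n}g'\circ\tau^n$, and let $\mathcal N:=\{g:\int s_g\,dx=0\}$.

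For $g\in\mathcal N$, the function $s_g$ has a Lipschitz primitive $u_g$ on $\T$. The derivative of $\widetilde g:=g+u_g-u_g\circ T$ vanishes almost everywhere on $H$. Almost everywhere off $H$ it equals
\[
(g'+s_g)(x)-(g'+s_g)(x+\tfrac12).
\]
In particular $\widetilde g$ has Lipschitz constant at most $4\|g'\|_\infty$. The function $s_g$ is continuous off the forward orbit of $2c$, hence at $c$ and at $c+\frac12$. So the displayed expression tends to $2D_\xi[g]$ at $c$ and to $-2D_\xi[g]$ at $c+\frac12$, for a triple $\xi$ independent of $g$.

Every functional $D_\xi[\cdot]$ integrates $g'$ against a purely atomic measure, which is non-zero by \ref{sub:char}. The functional defining $\mathcal N$ integrates $g'$ against an absolutely continuous measure. Thus no $D_\xi[\cdot]$ vanishes on $\mathcal N$. Let $\mathcal N_n$ be the space of trigonometric polynomials of degree at most $n$ in $\mathcal N$. The union of these spaces is $C^1$-dense in $\mathcal N$. By compactness of $\Xi(\Sigma)$, the linear family $\mathcal N_n$ is twisting for large $n$.

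Now choose $g\in\mathcal N$ with $D_\xi[g]>0$ for the triple found above. Subtract from it a large multiple of a $C^1$ function which is zero on $H$ and positive elsewhere. This does not change $s_g$, and it achieves
\[
\widetilde g\le\widetilde g|_H-\varepsilon\dist(\cdot,H)\qquad\text{for some }\varepsilon>0 .
\]
By the Lipschitz bound, this property is $C^1$-open in $\mathcal N$. Hence, for large $n$, $\mu$ is the only maximizing measure on a non-empty open subset of $\mathcal N_n$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:blaschke}}

We have $T_a(0)=0$ and
\[
T_a'(x)=1+\sum_{j=1}^{d-1}\frac{1-|a_j|^2}{|\chi_1(x)-a_j|^2}>1 ,
\]
so $(T_a,\pm\log T_a')$ is an analytic family, and $T_0(x)=dx\bmod1$. For $a=(\varepsilon\zeta,0,\dots,0)$ with $|\zeta|=1$ we have, in the $C^1$ norm,
\[
\log T_a'=\log d+\frac{2\varepsilon}d\operatorname{Re}(\bar\zeta\chi_1)+O(\varepsilon^2).
\]
Dominated convergence in the series defining the slopes gives, for every $\xi\in\Xi(\Sigma)$,
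\[
\lim_{\varepsilon\to0}\frac{D_\xi(a)}{\varepsilon}=\pm\frac2d\operatorname{Re}\big(\bar\zeta D_\xi[\chi_1]\big).
\]
By \ref{sub:char} this is non-zero for a suitable $\zeta$. Hence both families are twisting, and Theorem \ref{thm:main} applies with $m=2d-2$. The largest Lyapunov exponent is $\beta$ for the sign $+$, and the smallest is $-\beta$ for the sign $-$. Each of them is real-analytic on the corresponding set $\Omega$. \qed

\end{document}
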